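\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Hm}{\mathscr H}
\newcommand{\bM}{\mathbf M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}

\title[Singular sets of harmonic maps]{Rectifiability and sharp estimates for singular sets of harmonic maps from Alexandrov and Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

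\begin{abstract}
We prove that an energy minimizing map from an $n$-dimensional Alexandrov space without boundary, or from a noncollapsed Ricci limit space, to a closed simply connected manifold has gradient in weak $L^3$, and that its singular set is $(n-3)$-rectifiable with locally finite measure. The bounds depend only on the dimension, the lower curvature and volume bounds, and the target. This extends the theorem of Naber--Valtorta to domains on which no monotonicity formula is available. The main new fact is that the singularities of a minimizer are repelled by the curvature of the domain.
\end{abstract}

\maketitle

\section{Introduction}

Harmonic maps with singular domain or target have been studied since the work of Gromov--Schoen \cite{GS}. If the domain has a lower curvature bound, and the target is nonpositively curved or the image is small, then minimizers are Lipschitz \cite{ZZ,MS,Gi2,Ge}. For a general compact target they have singularities, and one wants to know the size and the shape of the singular set.

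On a smooth $n$-dimensional domain this is well understood. Schoen--Uhlenbeck \cite{SU} showed that the singular set has dimension at most $n-3$. Simon \cite{Si1} proved that it is rectifiable when the target is analytic. Cheeger--Naber \cite{CN} bounded the gradient in $L^p$ for $p<3$. Finally Naber--Valtorta \cite{NV} proved, for all targets, that the gradient is in weak $L^3$ and that the singular set is rectifiable with locally finite $(n-3)$-dimensional measure. These results rest on the monotonicity formula, and their constants depend on a two-sided curvature bound and on the injectivity radius. For Alexandrov spaces one has the following counterpart of the Schoen--Uhlenbeck theorem (see also Shi \cite{Sh} for measurable metrics).

\begin{thm}[Lin \cite{Lin}, Ge--Jiang--Zhang \cite{GJZ}]
An energy minimizing map from a domain in an $n$-dimensional Alexandrov space to a compact Riemannian manifold is locally Lipschitz outside a closed set of Hausdorff dimension at most $n-3$.
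\end{thm}

\begin{ques}
Does the theorem of Naber--Valtorta hold when the curvature of the domain is only bounded from below?
\end{ques}

In this paper we show that it does for simply connected targets, and that a lower bound on the Ricci curvature is enough. Write $\mu=\Hm^n$. The regularity scale of a map $u$ is
\[
r_u(x)=\sup\{s\le 1/4:\ |\nabla u|\le 1/s\ \text{ a.e. on }B_s(x)\},
\]
and $\Sing u=\{r_u=0\}$ is the set of points near which $u$ is not Lipschitz.

\begin{thm}\label{main}
Let $n\ge3$ and let $N$ be a closed, connected, simply connected smooth Riemannian manifold. Let $M$ be either an $n$-dimensional Alexandrov space without boundary and with curvature $\ge-1$, or a Gromov--Hausdorff limit of complete $n$-manifolds with ${\rm Ric}\ge-(n-1)$. Assume $\mu(B_1(p))\ge v>0$, and let $u:B_2(p)\to N$ be energy minimizing. Then $\Sing u$ is $(n-3)$-rectifiable, and there is $C=C(n,v,N)$ such that
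\begin{equation}\label{maineq}
\mu\big(B_r(\{r_u\le r\})\cap B_1(p)\big)\le Cr^3\qquad\text{for all }r>0.
\end{equation}
In particular,
\[
\Hm^{n-3}(\Sing u\cap B_1(p))\le C,\qquad \mu(\{|\nabla u|>t\}\cap B_1(p))\le Ct^{-3}.
\]
\end{thm}

The map $x/|x|$ shows that the exponent $3$ is optimal. To our knowledge the uniform estimate is new even when $M$ is smooth. For $n=3$ it bounds the number of singular points. We can also locate the singularities. Let $\mathcal S^j(M)$ be the set of points at which no tangent cone splits off $\R^{j+1}$.

\begin{thm}\label{main2}
In the setting of Theorem \ref{main}, the following hold at $\Hm^{n-3}$-almost every $x\in\Sing u$. Every tangent map at $x$ is defined on a cone $\R^{n-3}\times C(Y)$ and depends only on the variable in $Y$. Moreover $x$ is either a regular point of $M$ or belongs to $\mathcal S^{n-3}(M)$.
\end{thm}

Thus almost no singular point lies on an edge of $M$, that is, in $\mathcal S^{n-2}\setminus\mathcal S^{n-3}$, although the edges may be dense.

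The difficulty is the following. At each scale, the error in the monotonicity formula is of first order in the deviation of $M$ from a cone. The Bishop--Gromov inequality makes at best the squares of these deviations summable. So the normalized energy may drift, and the sum on which \cite{NV} relies may diverge. We treat three regimes in different ways.

Where $M$ is almost Euclidean, we show that a minimizer gains energy by moving its singularities away from curvature (Proposition \ref{repel}). Hence along most of the singular set the curvature decays so fast that the errors are summable. The sign is the one behind Xin's theorem \cite{Xi} that nonconstant harmonic maps from $S^n$, $n\ge3$, are unstable. On an edge, a rearrangement argument shows that there are no top-dimensional singularities at all (Proposition \ref{edge}). Near $\mathcal S^{n-3}(M)$ we use conformal invariance. The possible densities are energies of harmonic spheres, and these form a null set by Sard's theorem. A drifting density has to cross a gap in this set, and we show that this happens only on a small set (Lemma \ref{drift}). Sard's theorem plays a similar role for perturbed gradient flows \cite{Be}.

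We also use the projection method of Hardt--Kinderlehrer--Lin \cite{HKL,HL}, a penalization as in Chen--Struwe \cite{CS}, covering arguments in the manner of \cite{CN,NV}, and the structure theory of Cheeger--Jiang--Naber \cite{CJN} and Li--Naber \cite{LN}.

\begin{rem}
Simple connectivity of $N$ enters only through Lemma \ref{proj}. We do not treat other targets. Sections 3--6 are valid on every noncollapsed ${\rm RCD}$ space without boundary, so the conclusions of Theorem \ref{main} hold near the regular points of any such space.
\end{rem}

Sect.~2 collects facts about the domain. In Sect.~3 we prove compactness and an approximate monotonicity formula. Sect.~4 deals with cones and coverings, and Sect.~5 with harmonic coordinates. In Sect.~6 we prove the repulsion estimate and settle the almost Euclidean case. The last section contains the proofs of Theorems \ref{main} and \ref{main2}.

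\section{Preliminaries}

\subsection{Spaces and conventions}
The spaces in Theorem \ref{main} are noncollapsed ${\rm RCD}(-(n-1),n)$ spaces without boundary \cite{Pe,DG2}, and this class is closed under noncollapsed limits \cite{DG2,BNS}. We use its standard calculus: the Bishop and Bishop--Gromov inequalities, the Poincar\'e inequality, Laplacian comparison, cut-off functions with bounded Laplacian, gradient estimates \cite{Ji,JLZ}, the Bochner inequality with Hessian term and the identity $\Delta=\tr\Hess$ \cite{Gi1,Ha}, volume cone rigidity \cite{DG1}, and the stability of Sobolev spaces \cite{GMS,AH}.

Throughout, $k=n-3$. Constants $c,C$ depend on $n,v,N$ and on parameters already fixed. The exponent $\gamma\in(0,1/2)$ is decreased finitely many times. Balls are centered in $B_{3/2}(p)$ and are small. A \emph{scale} is a number $2^{-j}$, and sums over $s$ run over scales. When a ball of radius $s$ is rescaled to unit size, the Ricci bound becomes $-\kappa$ with $\kappa=(n-1)s^2$.

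Let $\V(x,s)\le1$ be the ratio of $\mu(B_s(x))$ to the volume of a hyperbolic ball of radius $s$. It is nonincreasing in $s$. Put
\[
D(x,s)=\V(x,s)-\V(x,8s)+s^2 .
\]
Then
\begin{equation}\label{D}
\sum_sD(x,s)\le C,\qquad |D(x,s)-D(y,s)|\le C\,d(x,y)/s .
\end{equation}
Let $d_x=d(x,\cdot)$ and $f_x=d_x^2/2$. After rescaling $s$ to $1$, the Laplacian comparison tested with a radial cut-off function gives
\begin{equation}\label{lap}
|\mathbf\Delta f_x-n\mu|(B_4(x))\le CD(x,s).
\end{equation}

The \emph{content} of a family of balls is the sum of the $k$-th powers of their radii. We shall use the following observation.
\begin{equation}\label{colour}
\parbox{11cm}{If no point lies in more than $Q$ of the balls $B_{2t_i}(x_i)$, then a finite family $\{B_{t_i}(x_i)\}$ splits into $Q$ disjoint subfamilies.}
\end{equation}
Indeed, colour the balls in order of decreasing radius. A ball meets an earlier one only if its center lies in the double of that ball.

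\subsection{Singular strata}
A ball $B_t(x)$ is \emph{$(k+1,\epsilon)$-splitting} if it is $\epsilon t$-close to a ball in a product $\R^{k+1}\times Z$. For the spaces in Theorem \ref{main}, $\mathcal S^k(M)$ is $k$-rectifiable \cite{LN,CJN}, and the following packing estimate holds.

\begin{prop}\label{strata}
For each $\epsilon>0$ there are $\beta,C>0$ with this property. If the balls $B_{s_i}(x_i)$ are disjoint, $x_i\in B_R(y)$, $s_i\le R$, and no $B_t(x_i)$ with $\beta s_i\le t\le R$ is $(k+1,\epsilon)$-splitting, then $\sum s_i^k\le CR^k$.
\end{prop}

\begin{proof}
For Alexandrov spaces this is \cite[Theorem 1.3]{LN}. For Ricci limits we use the neck structure and neck decomposition theorems \cite[Theorems 2.9 and 2.12]{CJN}. They cover $B_{2R}(y)$, up to a $\mu$-null set, by pieces of two kinds, with radii at most $R/10$ and total content at most $CR^k$.

A piece of the first kind is a ball $B_{r_b}$ whose double is $(k+1,\epsilon/100)$-splitting. A piece of the second kind is $\mathcal N_a\cap B_{r_a}$, where $\mathcal N_a$ is a neck region in $B_{2r_a}$. It has a center set $\mathcal C_a$ with a radius function $r_z$ and a packing measure $\nu_a$. One has $\nu_a(B_r(z))\asymp r^k$ for $z\in\mathcal C_a$ and $r\ge r_z$, as long as $B_{2r}(z)\subset B_{2r_a}$. If a point $z$ of this piece has distance $d$ from $\mathcal C_a$, then its nearest center $z'$ has $r_{z'}\le d$. Moreover $z$ lies off the axis of an approximating cone $\R^k\times C(Z)$ at scale $d$, so $B_{c(\epsilon)d}(z)$ is $(k+1,\epsilon/100)$-splitting.

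Let $\nu$ be the sum of the measures $\nu_a|_{B_{3r_a/2}}$ and of point masses $r_a^k,r_b^k$ at the centers of the pieces. Its total mass is at most $CR^k$, so it suffices to show $\nu(B_{s_i}(x_i))\ge cs_i^k$. Take $\tau\ll c(\epsilon)$ and $\beta=\tau^2$. If $B_{\tau^2s_i}(x_i)$ is almost covered by pieces of radius at most $\tau s_i$, the claim follows by comparing volumes. Otherwise this ball contains a point $z$ of a larger piece. The hypothesis on $x_i$ excludes the first kind, and for the second kind it forces $d\le100\tau^2s_i/c(\epsilon)\le\tau s_i/10$. Then $\nu_a(B_{\tau s_i/10}(z'))\ge c(\tau s_i)^k$.
\end{proof}

\subsection{Harmonic coordinates}
For a harmonic map $\psi$ into $\R^n$ let $G=(\ip{\nabla\psi_i}{\nabla\psi_j})$, and let $\bar G_B$ be its mean over a ball $B$. To \emph{normalize on $B$} is to replace $\psi$ by $\bar G_B^{-1/2}\psi$ and to rescale $B$ to radius one. Let $\omega(B)=\fint_B|G-I|$, computed after this normalization.

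We call $\psi$ a \emph{chart} if it is a homeomorphism onto an open set and if, normalized on any ball $B$ in its domain, it is a $\frac1{100}$-Gromov--Hausdorff approximation from $B$ to a Euclidean unit ball. For a ball $B$ of radius $r$ in a chart, put
\[
a(B)=r^2+\sup_{B'\subset B}\omega(B'),\qquad a(x,s)=a(B_{200s}(x)).
\]
The transformation and canonical Reifenberg theorems (\cite[Section 7]{CJN}, and \cite{BNS,HP} for ${\rm RCD}$ spaces) give the following.

\begin{prop}\label{chart}
For each $a>0$ there is $\epsilon>0$ such that, if $s\le\epsilon^2$ and $\V(x,s/\epsilon)\ge1-\epsilon$, then $B_{2000s}(x)$ carries a chart with $a(B_{2000s}(x))\le a$.
\end{prop}

\subsection{Reifenberg theorems}
For a measure $\nu$ on $\R^n$ and $k\ge1$, let
\[
b_\nu(x,s)^2=\inf_L s^{-k-2}\int_{B_s(x)}\dist(z,L)^2\,d\nu(z),
\]
where $L$ runs over affine $k$-planes.

\begin{thm}\label{reif}
{\rm(i)} {\rm(\cite{NV}, \cite[Theorem 1.1]{Mi})} Let $B_{s_i}(x_i)\subset B_2$ be disjoint and $\nu=\sum s_i^k\delta_{x_i}$. If $\int_{B_r(x)}\int_0^rb_\nu^2\frac{ds}s\,d\nu\le Jr^k$ for all $B_r(x)\subset B_2$, then $\nu(B_1)\le C(n)\max\{1,J^{1/2}\}$.

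{\rm(ii)} {\rm(\cite{AT})} If $\Hm^k(F)<\infty$, $\nu=\Hm^k|_F$, and $\int_0^1b_\nu^2\frac{ds}s<\infty$ holds $\nu$-a.e., then $F$ is $k$-rectifiable.
\end{thm}

\section{Minimizing maps and approximate monotonicity}

Embed $N$ isometrically in $\R^\ell$ and write $e=|\nabla u|^2$. A map $u\in H^{1,2}$ with values in $N$ is \emph{minimizing} if no compactly supported modification lowers its energy. It then solves $\Delta u=-A(\nabla u,\nabla u)$, where $A$ is the second fundamental form of $N$. Put
\[
\theta(x,s)=s^{2-n}\int\Big(1-\frac{d_x^2}{s^2}\Big)_+^3e\,d\mu,\qquad
\W(x,s)=s^{-n}\int_{B_{s/4}(x)}|\ip{\nabla u}{\nabla f_x}|^2d\mu .
\]
The first two lemmas adapt known arguments.

\begin{lem}\label{proj}
Let $v\in H^{1,2}(B,\R^\ell)$ with $|v|\le C$. There is $\tilde v\in H^{1,2}(B,N)$, equal to $v$ a.e. on $\{v\in N\}$, such that
\[
\int_B|\nabla\tilde v|^2\le\int_B\big(1+C\dist(v,N)\big)|\nabla v|^2 .
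\]
\end{lem}

\begin{proof}
Since $N$ is simply connected, there are a compact polyhedron $\Sigma\subset\R^\ell\setminus N$ of codimension $3$ and a retraction $\Pi:\R^\ell\setminus\Sigma\to N$ with $|D\Pi|\le C/\dist(\cdot,\Sigma)$ on bounded sets, which is the nearest point projection near $N$ \cite[Section 6]{HL}. Take a smooth $\zeta$ equal to $0$ near $N$ and to $1$ near $\Sigma$, and put $\Pi_\xi(y)=\Pi(y-\zeta(y)\xi)$ for $\xi$ in a small ball. The mean over $\xi$ of $|D\Pi_\xi(y)|^2$ is at most $1+C\dist(y,N)$.

For a.e. $\xi$, the set $\{v-\xi\in\Sigma\}$ is null and $|\nabla v|/\dist(v-\xi,\Sigma)\in L^2$. Cutting off near $\Sigma+\xi$ then shows that $\Pi_\xi(v)\in H^{1,2}$, with the chain rule bound. Choose $\xi$ by Fubini's theorem.
\end{proof}

\begin{lem}\label{basic}
{\rm(i)} $\theta\le C$, and $(\fint_Be^q)^{1/q}\le C\fint_{2B}e$ for some $q>1$.

{\rm(ii)} There is $\epsilon_0>0$ such that $\theta(x,s)\le\epsilon_0$ implies $r_u\ge cs$ on $B_{s/4}(x)$.

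{\rm(iii)} Any sequence of minimizers, rescaled at scales $s_i\to0$, subconverges strongly in $H^{1,2}_{\rm loc}$ to a minimizer $w$ on a noncollapsed ${\rm RCD}(0,n)$ space $Z$ without boundary. The set of such limits is compact.
\end{lem}

\begin{proof}
(i) Let $\eta$ be a cut-off function between $B_s\subset B_t$ and let $\xi$ be a mean value of $u$. Lemma \ref{proj}, applied to $u+\eta(\xi-u)$, gives
\[
\int_{B_s}e\le C\int_{B_t\setminus B_s}e+\frac C{(t-s)^2}\int_{B_t}|u-\xi|^2 .
\]
Hole filling yields the Caccioppoli inequality. The first claim follows because $N$ is bounded. The second follows from the Sobolev--Poincar\'e inequality and Gehring's lemma \cite{BB}.

(ii) Let $\Theta(s)=s^{2-n}\int_{B_s(y)}e$ and let $h$ be the harmonic replacement of $u$ on $B_{s/2}(y)$. Then $|u-h|\le C$ and $\fint|u-h|^2\le C\Theta(s)$. So by (i),
\[
\int|\nabla(u-h)|^2\le C\int e\,|u-h|\le Cs^{n-2}\Theta(s)^{1+\gamma}.
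\]
The gradient estimate for $h$ gives $\Theta(\tau s)\le C(\tau^2+\tau^{2-n}\Theta(s)^\gamma)\Theta(s)$. Hence a small $\Theta(s)$ implies $\Theta(t)\le C(t/s)^{3/2}$ for $t\le s$. Rescale $s$ to $1$. The Riesz potential $\int e\,d_y^{1-n}$ is then bounded near $x$. As in \cite[Sections 3 and 5]{GJZ}, apply Duhamel's formula and the gradient bound for the heat kernel to $u$ times a cut-off function. This gives $|\nabla u|\le C$ near $x$.

(iii) We may assume $u_i\to w$ in $L^2_{\rm loc}$ and weakly in $H^{1,2}_{\rm loc}$. Let $v$ be a competitor for $w$ in $B_R$, and take uniformly bounded $v_i\to v$ strongly in $H^{1,2}(B_{R+1})$. Let $\eta$ be a cut-off function between $B_R$ and $B_{R+t}$. The maps $\eta v_i+(1-\eta)u_i$ have equi-integrable energy densities by (i), and their distance to $N$ tends to $0$ in measure. Apply Lemma \ref{proj} and minimality, and let $i\to\infty$ and then $t\to0$. We get $\limsup\int_{B_R}|\nabla u_i|^2\le\int_{B_R}|\nabla v|^2$. This gives minimality, and strong convergence on taking $v=w$. The same argument applies to sequences of limits.
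\end{proof}

By (i) and (ii), $\Hm^{n-2}(\Sing u)=0$. Note also that $\theta(x,s)\le Cs^2/r_u(x)^2$ for $s\le r_u(x)$. So in a convergent sequence, $r_{u_i}(x_i)\to0$ if and only if the limit of $x_i$ is singular.

The next estimate replaces the monotonicity formula. It will matter that the error is a power of $D$.

\begin{prop}\label{mono}
$\theta(x,s)-\theta(x,s/2)\ge c\,\W(x,s)-CD(x,s)^\gamma$.
\end{prop}

\begin{proof}
Rescale $s$ to $1$. We may assume that $D=D(x,s)$ is small.

\emph{Step 1: a vector field.} Following \cite{CC}, solve $\Delta f=n$ on $B_4$ with $f-f_x\in H^{1,2}_0$. By \eqref{lap}, $\int|\nabla(f-f_x)|^2\le CD$. Also $|\nabla f|\le C$ on $B_3$, so $|f-f_x|\le CD^\gamma$ on $B_2$. The Bochner inequality reads
\[
\tfrac12\mathbf\Delta(|\nabla f|^2-2f)\ge|\Hess f-g|^2-\kappa|\nabla f|^2 .
\]
Since $|\nabla f_x|^2=2f_x$, testing with a cut-off function gives $\int_{B_2}|\Hess f-g|^2\le CD^{1/2}$.

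For $t\in[\frac12,1]$ let $F=-\frac{t^2}8(1-2f/t^2)_+^4$ on $B_2$. It is supported in $B_{3/2}$, and $\nabla F$ and $\Delta F$ are bounded. Its Hessian is $CD^\gamma$-close in $L^2$ to the bounded tensor
\[
S=(1-d_x^2/t^2)_+^3\,g-6t^{-2}(1-d_x^2/t^2)_+^2\,df_x\otimes df_x .
\]
A direct computation gives
\[
t\partial_t\theta(x,t)=12t^{-n}\int(1-d_x^2/t^2)_+^2|\ip{\nabla u}{\nabla f_x}|^2-2t^{2-n}\mathcal I(u),
\]
where $\mathcal I(v)=\int\frac12|\nabla v|^2\tr S-S(\nabla v,\nabla v)$. It remains to bound $|\mathcal I(u)|$ by a power of $D$.

\emph{Step 2: penalization.} Let $\eta=\min\{1,(3-d_x)_+\}$. Let $U\ge0$ be smooth on $\R^\ell$, equal to $\dist(\cdot,N)^2$ near $N$, positive elsewhere, and constant outside a ball. For maps $v$ equal to $u$ where $\eta=0$, put
\[
E_\epsilon(v)=\int_{B_3}|\nabla v|^2+(\epsilon\eta)^{-2}U(v).
\]
Let $v$ be a minimizer, bounded by truncation. Let $Q$ be its potential term and $m(\epsilon)=E_\epsilon(u)-E_\epsilon(v)\in[0,C]$. The equation for $v$ gives $\epsilon^2\eta^2|\Delta v|^2\le C(\epsilon\eta)^{-2}U(v)$. Integration by parts and the Bochner inequality, first with $(\eta-\tau)_+$ in place of $\eta$, give
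\[
\int\eta^2|\nabla v|^4\le C\int\eta^2|\Hess v|^2+C\int|\nabla v|^2\le C\int\eta^2|\Delta v|^2+C .
\]
By Lemma \ref{proj}, minimality and Young's inequality,
\[
m(\epsilon)\le C\int\dist(v,N)|\nabla v|^2\le CQ+C\epsilon^2\int\eta^2|\nabla v|^4\le CQ+C\epsilon^2 .
\]
Using $v$ as a competitor for $E_{2\epsilon}$ gives $\frac34Q\le m(2\epsilon)-m(\epsilon)$. Hence $m(\epsilon)\le\frac C{1+C}m(2\epsilon)+C\epsilon^2$, and so $m(\epsilon)\le C\epsilon^{2\sigma}$ for some $\sigma>0$.

\emph{Step 3.} Now let $v$ minimize $E_\epsilon(v)+\epsilon^\sigma\int|v-u|^2$. By Step 2, $\int|v-u|^2\le C\epsilon^\sigma$. Since $E_\epsilon(v)\le E_\epsilon(u)$, the equation for $u$ and Lemma \ref{basic}(i) give
\[
\int|\nabla(v-u)|^2+(\epsilon\eta)^{-2}U(v)\le2\int\ip{\nabla u}{\nabla(u-v)}\le C\int e\,|u-v|\le C\epsilon^{\gamma}.
\]
On $B_2$ we have $\Delta v=\frac1{2\epsilon^2}DU(v)+\epsilon^\sigma(v-u)$, so $|\nabla v|\le C/\epsilon$ on the support of $F$. Multiplying the equation by $\ip{\nabla F}{\nabla v}$ yields
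\[
\int\tfrac12|\nabla v|^2\Delta F-\Hess F(\nabla v,\nabla v)=-\frac1{2\epsilon^2}\int U(v)\Delta F+O(\epsilon^\sigma).
\]
Thus $|\mathcal I(u)|\le C\epsilon^{\gamma}+C\epsilon^{-2}D^\gamma$. Take $\epsilon=D^{\gamma/4}$ and decrease $\gamma$.
\end{proof}

Call a scale $s$ \emph{$\lambda$-steady} for $x$ if $s\le\lambda^2$ and both $\theta(x,\cdot)$ and $\V(x,\cdot)$ oscillate by at most $\lambda$ over the scales in $[\lambda s,s/\lambda]$. Proposition \ref{mono} bounds the total variation of $\theta(x,\cdot)$. So the number of unsteady scales among $J$ consecutive ones is at most
\begin{equation}\label{unsteady}
C(\lambda)\Big(1+\sum D(x,s)^\gamma\Big)\le C(\lambda)J^{1-\gamma},
\end{equation}
where the sum runs over these scales.

\section{Cones and cylinders}

\subsection{Cylinders}
Let $(Z,w)$ be a limit as in Lemma \ref{basic}(iii), with $w$ nonconstant. Call $z$ a \emph{vertex} if $Z$ is a metric cone with tip $z$ and $w$ is constant on rays from $z$. Vertices are singular points. By the cone splitting principle \cite{CN,CJN}, the vertices, if there are any, form a Euclidean factor $\R^j$ of $Z$ along which $w$ is constant. Since $\Hm^{n-2}(\Sing w)=0$, we have $j\le k$.

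If $j=k$ and $z$ is a vertex, we call $(Z,z,w)$ a \emph{cylinder}. Then $Z=\R^k\times C(Y)$ and $w$ is given by a map $\phi:Y\to N$. The singular set is invariant under translations and dilations and is $\Hm^{n-2}$-null, so it is exactly the axis $\R^k$. The set of cylinders is compact. The cross-section $Y$ is a closed Alexandrov surface of curvature $\ge1$ \cite{Ke,LS}, hence conformal to $S^2$ or $\R P^2$ (see \cite{AB}). So $\phi$ lifts to a continuous weakly harmonic map $S^2\to N$, which is smooth and weakly conformal.

Fix a metric for the convergence in Lemma \ref{basic}(iii). We say that $x$ is \emph{$\delta$-cylindrical at scale $s$} if $s\le\delta$ and $(s^{-1}M,x,u)$ is within $\delta$ of a cylinder.

\begin{lem}\label{sard}
The set $\mathcal E$ of the values $\theta(z,1)$ of all cylinders is compact and has Lebesgue measure zero. Consequently, for each $\eta>0$ there is $\delta>0$ such that $\theta(x,\cdot)$ oscillates by at most $\eta$ over any interval of scales at which $x$ is $\delta$-cylindrical.
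\end{lem}

\begin{proof}
We have $\theta(z,1)=c_n\int_Y|\nabla\phi|^2$. By conformal invariance this integral is the energy of a smooth harmonic map $S^2\to N$, or half of it. Near any such map, the Lyapunov--Schmidt reduction \cite[Chapter 3]{Si2} gives a smooth function on a finite-dimensional ball whose critical values include the energies of all $C^{2,\alpha}$-nearby harmonic maps. Countably many such neighbourhoods suffice, and Sard's theorem applies.

At $\delta$-cylindrical scales, $\theta$ lies in a small neighbourhood of $\mathcal E$ and changes little from one scale to the next. So it stays in one component of a slightly larger neighbourhood, whose measure tends to zero with $\delta$.
\end{proof}

\begin{prop}\label{edge}
If the domain of a cylinder splits off $\R^{k+1}$, then it is $\R^n$.
\end{prop}

\begin{proof}
Otherwise $C(Y)=\R\times\mathbb C$ with the metric $dy^2+|z|^{2\alpha-2}|dz|^2$, where $0<\alpha<1$. The map $w$ is minimizing on $C(Y)$. Indeed, a better competitor could be used over a ball $B_L\subset\R^k$, with gain $cL^k$ and, by Lemma \ref{proj}, cut-off cost $O(L^{k-1})$. The energy on $C(Y)$ is
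\[
\iint\big(|D_zw|^2+|z|^{2\alpha-2}|\partial_yw|^2\big)\,dz\,dy .
\]
Let $r$ be the distance to the tip. On $\{\pm y\ge0\}$, the map $w$ is a smooth function of $z/(r\pm y)^{1/\alpha}$, which is a conformal coordinate on $Y$ up to orientation. So $|D_zw|\le Cr^{-1/\alpha}$ and $|\partial_yw|\le C/r$. The function $m(z)=\int|\partial_yw|^2dy$ is homogeneous of degree $-\alpha$. It is not zero, since otherwise the vertices would fill $\R^{k+1}$.

For $|\xi|=1$ let $\Phi(y,z)=(y,z+\chi\xi)$. Here $\chi$ is a product cut-off function, equal to $1$ on the box $\{|y|\le L,\ |z|\le L^{1/\alpha}\}$ and supported in its double. We compare $w$ with $w\circ\Phi^{-1}$. On the box the first term of the energy does not change. The region between the two boxes carries energy $O(L)$, and the derivatives of $\chi$ alter it by a factor $1+O(L^{-1/\alpha})$. This error tends to $0$ because $\alpha<1$. So as $L\to\infty$ the change of energy tends to the absolutely convergent integral
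\[
\int_{\mathbb C}m(z)\big(|z+\xi|^{2\alpha-2}-|z|^{2\alpha-2}\big)\,dz .
\]
Averaging over $\xi$ amounts to replacing $m$ by $c|z|^{-\alpha}$ with $c>0$. Symmetrize under the reflection that exchanges $0$ and $-\xi$. The result is
\[
\frac c2\int\big(|z|^{-\alpha}-|z+\xi|^{-\alpha}\big)\big(|z+\xi|^{2\alpha-2}-|z|^{2\alpha-2}\big)\,dz<0,
\]
which contradicts minimality.
\end{proof}

\subsection{Coverings}
\begin{lem}\label{split}
Given $\delta,\rho\in(0,1)$ there is $\lambda>0$ with the following property. Suppose $r_u(x)\le\lambda s$ and $x$ is not $\delta$-cylindrical at scale $s$. Then the points of $B_{4s}(x)$ for which $s$ is $\lambda$-steady are covered by at most $C_0\rho^{1-k}$ balls of radius $\rho s$, where $C_0=C_0(n)$. If $k=0$ there are no such points.
\end{lem}

\begin{proof}
Take counterexamples with $\lambda\to0$ and pass to a limit. The limit of $x$ is singular. By volume cone rigidity and Proposition \ref{mono}, every limit of steady points is a vertex. If the vertices form $\R^j$ with $j<k$, the covering exists for small $\lambda$. If $j=k$, the limit of $x$ lies on the axis, so $x$ is eventually $\delta$-cylindrical. Both cases are contradictions.
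\end{proof}

\begin{lem}\label{count}
Given $\delta$ there are $\beta,C>0$ with the following property. Consider the points $x\in B_s(y)$ with $r_u(x)\le\beta2^{-J}s$ that are not $\delta$-cylindrical at any scale in $[2^{-J}s,s]$. They are covered by at most $C2^{(k-1/2)J}$ balls of radius $2^{-J}s$.
\end{lem}

\begin{proof}
We argue as in \cite{CN}. Choose a scale $\rho$ with $C_0\rho\le\rho^{3/4}$, leaving room for recentering the balls, and let $\beta=\lambda$ be as in Lemma \ref{split}. By \eqref{unsteady} each point has $o(J)$ unsteady scales, so there are $2^{o(J)}$ possible sets of unsteady scales. Fix one such set and refine the covering in steps of ratio $\rho$. Use Lemma \ref{split} at steady scales and the doubling property at the others. This gives $2^{(k-3/4)J+o(J)}$ balls.
\end{proof}

A \emph{$\beta$-packing} is a finite family of disjoint balls $B_{r_i}(x_i)$, whose radii are scales, with $r_u(x_i)\le\beta r_i$. Its \emph{mass} in $B_R(y)$ is $R^{-k}\sum r_i^k$, summed over the members with $x_i\in B_R(y)$ and $r_i\le R$. A \emph{$\delta$-neck} in $B_R(y)$ is a finite family of disjoint balls $B_{s_i}(x_i)$, with $x_i\in B_R(y)$ and $s_i\le R$, such that $x_i$ is $\delta$-cylindrical at all scales in $[s_i,R]$. Its mass is $R^{-k}\sum s_i^k$. The next lemma reduces packings to necks. It allows each member to be handed over to another estimate below a scale $t_i$.

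\begin{lem}\label{cover}
Given $\delta$ and $C_1$ there is $\lambda>0$ with the following property. Let $\{B_{r_i}(x_i)\}$ be a $\lambda$-packing, $R_0$ a scale, and $t_i\ge0$. Assume:
\begin{itemize}
\item[(a)] every $\delta$-neck in a ball of radius at most $R_0$, made of balls $B_{s_i}(x_i)$ with $s_i\ge r_i$, has mass at most $C_1$;
\item[(b)] each $x_i$ has at most $J$ $\lambda$-unsteady scales in $(\max\{r_i,t_i\},R_0]$;
\item[(c)] in each ball of radius $R\le R_0$, the members with $t_i\ge R$ have mass at most $K'$.
\end{itemize}
Then the mass in any ball of radius $R_0$ is at most $C(J)(1+K')$.
\end{lem}

\begin{proof}
Choose a scale $\rho$ with $(C_1+1)C_0\rho\le\frac12$, and $\lambda$ as in Lemma \ref{split}. Let $K(j)<\infty$ be the supremum, over balls $B_R(y)$ with $R\le R_0$, of the mass of the members with at most $j$ unsteady scales in $(\max\{r_i,t_i\},R]$. Put $K(-1)=0$. Fix such a ball and these members.

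Those that are $\delta$-cylindrical at all scales in $[r_i,R]$ form a neck. For each of the others, let $s_i\in[r_i,R]$ be the largest scale at which $x_i$ is not $\delta$-cylindrical. Select disjoint balls $B_{2s_i}(x_i)$ in order of decreasing radius. Either only one ball is selected, or the selected balls form a neck. So $\sum s_i^k\le(C_1+1)R^k$ over the selection. Each remaining center $x_l$ lies in a selected $B_{4s_i}(x_i)$ with $r_l\le s_i$.

Divide the members assigned to such a ball into four groups.
\begin{itemize}
\item Those with $r_l>\rho s_i$ have content at most $Cs_i^k$, by disjointness.
\item Those with $t_l\ge s_i$ have content at most $CK's_i^k$.
\item Among the rest, those for which $s_i$ is unsteady have content at most $CK(j-1)s_i^k$.
\item The others have content at most $C_0\rho K(j)s_i^k$, by Lemma \ref{split}.
\end{itemize}
Thus $K(j)\le C(1+K'+K(j-1))+\frac12K(j)$, and the lemma follows by induction.
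\end{proof}

\section{Estimates in harmonic coordinates}

In a chart we write $y=\psi$, we use $D$ and $\Delta_0$ for the Euclidean derivative and Laplacian, and we put
\[
\Gamma=\frac G{\sqrt{\det G}},\qquad P=(\partial_iu\cdot\partial_ju),\qquad \bM=\mathbf\Delta G+2\kappa G\mu .
\]
The matrix-valued measure $\bM$ plays the role of the Ricci curvature. Below, $o(1)$ tends to $0$ with $a$.

\begin{lem}\label{coord}
Let $a(x,s)\le a$. Normalize on $B_s(x)$, with $\psi(x)=0$. For each fixed $p<\infty$, if $a$ is small, the following hold on $B_{100}$.
\begin{itemize}
\item[(i)] $G\le(1+Ca)I$ and $\|G-I\|_p+\|G^{-1}-I\|_p\le C_pa$.
\item[(ii)] $\mu=(\det G)^{-1/2}dy$. Each $f\in H^{1,2}$ lies in $W^{1,3/2}(dy)$, and $|\nabla f|^2=G(Df,Df)$. For some fixed $q_1>1$ we have $\|P\|_{q_1}\le C$ and $W^{1,2q_1}(dy)\subset H^{1,2}$.
\item[(iii)] $\bM\ge0$, $\tr\bM(B_{100})\le Ca$ and $\|DG\|_{3/2}\le C\sqrt a$. The potential $\int|y-z|^{2-n}d\tr\bM(z)$ has $L^p$ norm at most $C_pa$.
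\item[(iv)] $1-\V(x,80s)\le C(\|G-I\|_{2n}+\|G^{-1}-I\|_{2n}+\kappa)\le Ca$. Moreover $f=f_x-|y|^2/2$ satisfies $\|f\|_{L^1(B_{80})}\le Ca$ and $\int_{B_{10}}|\nabla f|^2=o(a)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The means of $G$ over nested balls of comparable radii agree, as quadratic forms, up to a factor $1\pm Ca$. So the John--Nirenberg stopping time argument shows that $e^{-Cja}I\le G\le e^{Cja}I$ outside a set of measure $C2^{-j}$. This gives the $L^p$ bounds. By the Bochner inequality, $\bM\ge0$ and $\tr\bM\ge c|\nabla G|^2\mu$. The upper bound for $G$ is the mean value inequality for the subsolutions $(G(\xi,\xi)-1)_+$, $|\xi|=1$.

(ii) The first identity is the area formula. The formula for $|\nabla f|$ holds for smooth functions of $y$. By (i) and approximation it holds for $f\in W^{1,2q_1}(dy)$, and such $f$ lie in $H^{1,2}$. Conversely, let $\mathcal M$ be the maximal operator. The definition of a chart, used at the scale $d(z,z')$, and Jensen's inequality give
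\[
d(z,z')\le C\big(\mathcal M|G^{-1}|(z)\big)^{1/2}|\psi(z)-\psi(z')| .
\]
Combine this with $|f(z)-f(z')|\le Cd(z,z')(\mathcal M|\nabla f|(z)+\mathcal M|\nabla f|(z'))$. By Haj\l asz's characterization, $f$ is a Sobolev function of $y$, with a loss of integrability that tends to zero with $a$. This applies to $u$ and to Lipschitz functions, and the latter are dense in $H^{1,2}$.

(iii) Test $\mathbf\Delta(G-I)$ with a cut-off function. This bounds the mass of $\bM$, and hence $DG$. The same estimate on smaller balls, with $G\le2I$, gives $\tr\bM(B_t)\le Cat^{n-2}$ for metric balls. A Euclidean ball of radius $t$ lies in a metric ball of radius $Ct^{1-Ca}$. So $y\mapsto t^{2-n}\tr\bM(B_t(y))$ is at most $Cat^{-Ca}$ and has integral at most $Cat^2$. Interpolate and sum over the scales $t$.

(iv) By (i), $d_x\ge(1-Ca)|y|$. By (ii), $d_x(y)-|y|\le|y|\int_0^1|G^{-1}-I|(ty)\,dt$ for a.e. $y$. So $\|(d_x-|y|)_+\|_1\le C\|G^{-1}-I\|_{2n}$, which gives the bound for $\|f\|_1$. It also shows that $\int(90-d_x)_+d\mu$ falls short of its Euclidean value by at most $C(\|G-I\|_{2n}+\|G^{-1}-I\|_{2n})$. The Bishop and Bishop--Gromov inequalities now give the first claim. Next, $\mathbf\Delta f=(\mathbf\Delta f_x-n\mu)+(n-\tr G)\mu$ has total variation at most $Ca$ on $B_{40}$, by \eqref{lap}. Hence $\int_{B_{10}}|\nabla f|^2\le Ca\|f\|_{L^\infty(B_{40})}$. Finally $\|f\|_{L^\infty(B_{40})}=o(1)$, since $f$ is Lipschitz and small in $L^1$.
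\end{proof}

Thus the energy is $\int\Gamma:P\,dy$, and
\begin{equation}\label{eqG}
\dv\Gamma=0,\qquad\Delta_0G=\bM-2\kappa G\mu-\dv\big((\Gamma-I)DG\big).
\end{equation}
By (iv), $D(x,s)\le Ca(x,s)$. By (i), (iv) and H\"older's inequality, in the chart normalized on $B_s(x)$,
\begin{equation}\label{radial}
\int_{B_{1/4}}|y\cdot Du|^2dy\le C\W(x,s)+Ca(x,s)^\gamma .
\end{equation}
If $a\to0$ along a rescaled sequence, the charts converge to an isometry with $\R^n$. The energies converge, so $Du$ converges strongly in $L^2$.

The next lemma says that if $\bM$ is much smaller than $a$ on one ball, then the chart improves on \emph{all} smaller balls.

\begin{lem}\label{improve}
There is $\tau>0$ with the following property. Let $B$ have radius $r$, and let $a(B)\le a\le\tau$ and $r^2\le\tau^na$. If $\tr\bM(B)\le\tau^na$ after normalization on $B$, then $a(\tau B)\le a/2$.
\end{lem}

\begin{proof}
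Take counterexamples with $\tau\to0$. There are balls $B'\subset\tau B$ with $\omega(B')\ge a/4$. Normalize either on $\sqrt\tau B$ or on $B'$, and consider $(G-I)/a$. In both cases $\kappa=o(a)$. By Lemma \ref{coord}, $(G-I)/a$ is locally bounded in every $L^p$. By \eqref{eqG} its Laplacian is a bounded measure plus the divergence of a term that tends to $0$ in $L^1$. So it subconverges in every $L^p_{\rm loc}$ to a matrix function $h$ on $\R^n$ with
\[
\Delta_0h=\lim\bM/a,\qquad\partial_ih_{ij}=\tfrac12\partial_j\tr h .
\]
The mean of $h$ on $B_1$ is zero, and the means of $|h|$ on large balls grow at most logarithmically. Hence $h=0$ whenever $h$ is harmonic.

In the first normalization $\bM/a\to0$ by hypothesis, so $h=0$. By Lemma \ref{coord}(iv) and the Bishop--Gromov inequality,
\begin{equation}\label{vol}
1-\V(z,t)=o(a)\quad\text{uniformly for }z\in\sqrt\tau B,\ t\le\sqrt\tau r .
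\end{equation}

Now normalize on $B'$. Fix a point $z\in\R^n$, take it as the origin, and put $\zeta=(f_z-|y|^2/2)/a$. By Lemma \ref{coord}(iv), $\zeta$ is locally bounded in $L^1$ and $\sqrt a\,|\nabla\zeta|\to0$ in $L^2_{\rm loc}$. We still write $\zeta$ for a distributional limit. The identity $|\nabla f_z|^2=2f_z$ gives in the limit
\[
h(y,y)+2y\cdot D\zeta-2\zeta=0 .
\]
By \eqref{lap} and \eqref{vol}, $\mathbf\Delta f_z=n\mu+o(a)$, so $\Delta_0\zeta=-\tr h$. Now
\begin{align*}
\Delta_0\big(h(y,y)\big)&=(\Delta_0h)(y,y)+2y\cdot D\tr h+2\tr h,\\
\Delta_0(2y\cdot D\zeta-2\zeta)&=-2y\cdot D\tr h-2\tr h .
\end{align*}
Therefore $(\Delta_0h)(y-z,y-z)=0$ for every $z$. So $\Delta_0h=0$ and $h=0$, which contradicts $\omega(B')\ge a/4$.
\end{proof}

\section{Singularities are repelled by curvature}

We first show that the argument of \cite{NV} works at points where the curvature satisfies a Dini condition.

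\begin{prop}\label{dini}
There are $\sigma_1,\beta_1,C>0$ with the following property. Let $a(B_{400R}(y))\le\sigma_1$. Any $\beta_1$-packing whose centers satisfy
\begin{equation}\label{dinieq}
\sum_{r_i\le s\le R}a(x_i,s)^\gamma\le\sigma_1
\end{equation}
has mass at most $C$ in $B_R(y)$. The set $F$ of singular points in $B_R(y)$ that satisfy \eqref{dinieq} with $r_i=0$ is $k$-rectifiable and consists of regular points of $M$.
\end{prop}

\begin{proof}
By \eqref{unsteady} and \eqref{dinieq}, each center has boundedly many unsteady scales in $[r_i,R]$. So by Lemma \ref{cover}, with $t_i=0$, it suffices to bound the mass of a $\delta$-neck $\{B_{s_i}(x_i)\}$ for one small $\delta$. We keep the letter $R$ for its top scale. If $k=0$, the singular set of a cylinder is one point, so a neck has only one member. Let $k\ge1$. After subdividing, we may assume that the centers lie in a ball of radius $R/1000$ and that $s_i\le R/1000$.

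Fix the linear normalization of $\psi$ at the scale $R$. By \eqref{dinieq}, the means of $G$ on $B_s(x_i)$, $s\ge s_i/4$, are $I+O(\sigma_1)$. So $\psi$ is bi-Lipschitz on the centers, and the Euclidean balls of radius $s_i/2$ about them are disjoint. Given $\eta>0$, Lemma \ref{sard} and Proposition \ref{mono} give, for small $\delta$ and $\sigma_1$,
\begin{equation}\label{sumW}
\sum_{s_i\le s\le R}\W'(x_i,s)\le\eta,\qquad\text{where }\W'=\W+a^\gamma .
\end{equation}

Let $\nu=\sum s_i^k\delta_{x_i}$. Consider a Euclidean ball $B_s(x)$ about a center that contains at least two centers; otherwise $b_\nu(x,s)=0$. All centers in it have $s_i\le4s$. For orthonormal vectors $\xi_1,\dots,\xi_{k+1}$,
\[
\sum_j\int_{B_s(x)}|\xi_j\cdot Du|^2\ge cs^{n-2}.
\]
Otherwise, as $r_u(x)/s$ and $a$ tend to zero, we would get a limit with a $(k+1)$-dimensional disc of singular points.

Let $\lambda_1\ge\dots\ge\lambda_n$ and $\xi_j$ be the eigenvalues and eigenvectors of $\int_{B_s(x)}(z-\bar z)^{\otimes2}d\nu$, where $\bar z$ is the center of mass. Then
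\[
c\lambda_{k+1}s^{n-2}\le\sum_j\lambda_j\int_{B_s(x)}|\xi_j\cdot Du|^2\le\int_{B_s(x)}\int_{B_s(x)}|(y-z)\cdot Du(y)|^2dy\,d\nu(z).
\]
With \eqref{radial} this gives
\begin{equation}\label{jones}
b_\nu(x,s)^2\le Cs^{-k}\int_{B_s(x)}\W'(z,16s)\,d\nu(z).
\end{equation}
Let $K<\infty$ be the supremum of $t^{-k}\nu(B_t)$ over balls containing at least two centers. By \eqref{sumW}, \eqref{jones} and Fubini's theorem, $\int_{B_r}\int_0^rb_\nu^2\frac{ds}s\,d\nu\le C\eta K^2r^k$ for $r\le R/50$. Apply Theorem \ref{reif}(i) to the restriction of $\nu$ to a ball that almost realizes $K$. We get $K\le C\max\{1,\sqrt\eta K\}$. So $K\le C$ when $\eta$ is small, and the first claim follows.

On $F$ the chart is bi-Lipschitz and $\sum_s\W'\le C$. The first claim gives $\Hm^k(F\cap B_t)\le Ct^k$. The proof of \eqref{jones} applies to $\nu=\Hm^k|_{\psi(F)}$, so Theorem \ref{reif}(ii) shows that $F$ is rectifiable. For $k=0$, $F$ is finite. By Lemma \ref{coord}(iv), $\V(x,s)\to1$ as $s\to0$ for $x\in F$, so $x$ is regular.
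\end{proof}

The following is the key estimate. Without minimality one could only expect the bound $Cas$.

\begin{prop}\label{repel}
For every $\epsilon>0$ there is $a_0>0$ with the following property. Let $a(y,R)\le a\le a_0$ and normalize on $B_R(y)$. Then for some scale $s\in[a^3,a^2]$,
\[
\tr\bM\big(\{r_u\le2s\}\cap B_2\big)\le\epsilon\,a\,s .
\]
\end{prop}

\begin{proof}
Put $\bar a=a|\log a|$, and let $\|\cdot\|_{p,B}$ be the averaged $L^p$ norm. On a ball $B\subset B_{20}$ of radius $t\in[a^4,\frac12]$, the mean of $G$ is $I+O(\bar a)$. So metric and Euclidean balls of such radii are comparable, and Lemma \ref{coord} gives
\begin{equation}\label{loc}
\begin{gathered}
\|G-I\|_{p,B}+\|G^{-1}-I\|_{p,B}\le C_p\bar a,\\
\tr\bM(B)\le Cat^{n-2},\qquad\|DG\|_{3/2,B}\le C\sqrt a/t .
\end{gathered}
\end{equation}
Since $a^\gamma|\log a|\to0$, Proposition \ref{dini} bounds the content of every $\beta_1$-packing in $B_{10}$ with radii in $[a^4,1]$. In particular,
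\begin{equation}\label{net}
\{r_u\le t\}\cap B_{10}\ \text{ is covered by $Ct^{-k}$ balls of radius $t$, for }t\in[a^4,1].
\end{equation}
Fix a large power of two $L$ and small numbers $\delta,\eta$.

\emph{Step 1: choice of the scale.} Call $z\in B_5$ \emph{exceptional} at scale $t$ if $r_u(z)\le t$ and no point of $B_{2t/\beta_1}(z)$ is $\delta$-cylindrical at scale $t$. We claim that for some $t\in[La^3,La^2]$ these points are covered by at most $\eta t^{-k}$ balls of radius $t$. Choose $\rho$ small and then $\lambda$ much smaller.

First consider the exceptional $z$ such that $t$ is $\lambda$-unsteady for every point of $B_{2t/\beta_1}(z)$. For each $t$ take a maximal $t$-separated set of them, with $n_t$ elements. By \eqref{unsteady} every point has at most $C(\lambda)$ unsteady scales in our range. So the balls $B_{2t/\beta_1}(z)$, taken over all $t$, have overlap at most $C(\lambda)$. By \eqref{colour}, $\sum_tn_tt^k\le C(\lambda)$. Hence $n_tt^k\le C(\lambda)/|\log a|$ for some $t$. Fix this $t$.

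For any other exceptional $z$ there is $x\in B_{2t/\beta_1}(z)$ for which $t$ is $\lambda$-steady. By Lemma \ref{basic}(ii), $\theta(x,t/\lambda)\ge\epsilon_0$. So $\theta(x,\lambda t)\ge\epsilon_0/2$ and $r_u(x)\le C\lambda t$. Since $x$ is not $\delta$-cylindrical at scale $t$, it is not $\delta'$-cylindrical at scale $t/\rho$, for some $\delta'=\delta'(\delta,\rho)$. Apply \eqref{net} and Lemma \ref{split} at the scale $t/\rho$. They show that these $x$, and hence these $z$, are covered by $C\rho t^{-k}$ balls of radius $t$. This proves the claim. Put $s=t/L$.

\emph{Step 2: a random translation.} Let $\chi$ be a smooth cut-off function between $B_3$ and $B_4$. Let $\xi$ be uniformly distributed in the Euclidean unit ball, and put $\Phi(y)=y+s\chi(y)\xi$. Compare $u$ with $u\circ\Phi^{-1}$, change variables, and take the expectation $\mathbb E$. Since $\mathbb E\xi=0$,
\begin{equation}\label{var}
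0\le\int(\mathbb E\,\Gamma\circ\Phi-\Gamma):P+Cs\,\mathbb E\int|\Gamma\circ\Phi-\Gamma||P|+Cs^2 .
\end{equation}
We have $\mathbb E\,G(y+r\xi)-G(y)=K_r*\Delta_0G(y)$ for a kernel $K_r\ge0$ supported in $B_r$. It satisfies $K_r\le C|y|^{2-n}$, $|DK_r|\le C|y|^{1-n}$, and $K_r\ge cr^{2-n}$ on $B_{r/2}$. The differential of $G\mapsto\Gamma$ at $I$ is $H\mapsto H-\frac12(\tr H)I$. So we define
\[
H(y)=\int K_{s\chi(y)}(y-z)\,d\bM(z)\ge0,\qquad
E=\mathbb E\,\Gamma\circ\Phi-\Gamma-\big(H-\tfrac12(\tr H)I\big).
\]
By Lemma \ref{coord}(iii), $\|H\|_{p,B}\le C_pa$ on balls of radius at least $s$.

Cover $B_4$ by balls $Q$ whose radius $t_Q$ is a scale comparable to $\max\{s,\min\{r_u,1\}/10\}$ at the center. By \eqref{net} we may use at most $Cr^{-k}$ balls of each radius $r$. If $t_Q>s$, we arrange that $|\nabla u|\le1/t_Q$ on $4Q$. Then (since $|P|\le C|G^{-1}|\,e$) we have $\|P\|_{p,B}\le C_pt_Q^{-2}$ for every fixed $p$, on all balls $B\subset3Q$ of radius at least $s$. If $t_Q=s$, we still have $\|P\|_{q_1,Q}\le Cs^{-2}$.

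By \eqref{eqG}, $E$ consists of three terms. The first is the Taylor remainder of $\Gamma$. It is bounded by $|G\circ\Phi-G|$ times a factor that is $O(\bar a)$ in every $L^p$. The second comes from $DK*((\Gamma-I)DG)$, and the third is of order $\kappa s^2$. So \eqref{loc} gives
\[
\|E\|_{5/4,Q}\le C\bar a\sqrt a\,s/t_Q .
\]
Also $\|E\|_{p,Q}\le C_p\bar a$ for all fixed $p$. Interpolating between the two bounds when $t_Q=s$, we get in all cases $\int_Q|E||P|\le Ca^{1+\gamma}s\,t_Q^k$. The sum over $Q$ is at most $Ca^{1+\gamma}s|\log s|=o(as)$. In the same way $\int|\Gamma\circ\Phi-\Gamma||P|\le Cs|\log s|$. Since $s\le a^2$, the last two terms of \eqref{var} are $o(as)$ as well. Hence
\begin{equation}\label{key}
\int H:T\le o(as),\qquad\text{where }T=\tfrac12(\tr P)I-P .
\end{equation}

\emph{Step 3: the sign of $T$.} On a cylinder over $\R^n$ the map $\phi$ is weakly conformal. So
\[
T=\tfrac12e\,(g_{\R^k}+dr^2)\ge0,
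\]
where $r$ is the distance to the axis, and $e>0$ almost everywhere. Hence the integral of $T$ over any ball is positive definite.

Write $T=T^+-T^-$ by the spectral theorem, and fix $q_2\in(1,q_1)$. Let $z\in B_5$ be nonexceptional with $r_u(z)\le t$. By compactness, $\|T^-\|_{q_2,B_{4t}(z)}\le\Psi t^{-2}$, where $\Psi\to0$ as $\delta,a\to0$. If moreover $r_u(z)\le2s$, then $z$ is within $Cs$ of the axis. So for $\delta$ and $a$ small in terms of $L$, we have $\int_{B_{s/2}(z)}T^+\ge cs^{n-2}I$, with $c$ independent of $L$. By Step 1 and \eqref{loc}, the exceptional points carry $\bM$-mass at most $Ca\eta t$. Therefore
\[
\int H:T^+\ge c\,\tr\bM\big(\{r_u\le2s\}\cap B_2\big)-CL\eta\,as .
\]
By \eqref{net}, Step 1 and H\"older's inequality,
\[
\int_{\{r_u\le t\}}H:T^-\le Ca\,t^{n-2}(\Psi+\eta)t^{-k}=CL(\Psi+\eta)\,as .
\]
The set $\{r_u>t\}$ is covered by balls $Q$ with $t_Q\ge ct$. On these, $\int_{B_s(z)}|y-z|^{2-n}|P|\,dy\le Cs^2t_Q^{-2}$ for $z\in2Q$. Thus
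\[
\int_{\{r_u>t\}}H:T^-\le C\sum_{t_Q\ge ct}s^2t_Q^{-2}\,a\,t_Q^{n-2}=Cas\sum_{t_Q\ge ct}\frac s{t_Q}\,t_Q^k\le\frac{Cas}L .
\]
Insert these bounds in \eqref{key}. Choose $L$ large, then $\delta$ and $\eta$ small, and then $a$ small.
\end{proof}

\begin{cor}\label{step}
If $a(y,R)\le a$ and $a$ is small, there is a scale $s\in[a^4R,R/2]$ such that every $s$-separated subset of
\[
\{x\in B_R(y):\ r_u(x)\le s,\ a(x,s)>a/2\}
\]
has at most $\frac12(R/s)^k$ points.
\end{cor}

\begin{proof}
Normalize on $B_R(y)$. Let $s_1$ be the scale in Proposition \ref{repel}, and let $s$ be the largest scale below $\tau s_1/200$. For $x$ in the set, $B_{s_1}(x)\subset\{r_u\le2s_1\}$, because $r_u$ is $1$-Lipschitz. By Lemma \ref{improve}, $\tr\bM(B_{s_1}(x))\ge\frac12\tau^nas_1^{n-2}$. So a separated subset has at most $C(\tau)\epsilon s^{-k}$ points. Take $\epsilon$ small.
\end{proof}

We can now remove the Dini condition.

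\begin{prop}\label{flat}
There are $a_1,C>0$ with the following property. If $a(B_{400R}(y))\le a_1$, then every $\beta_1$-packing has mass at most $C$ in $B_R(y)$. The set $\Sing u\cap B_R(y)$ is $k$-rectifiable, and $\Hm^k$-almost all of its points are regular points of $M$.
\end{prop}

\begin{proof}
Let $a_1=2^{-j_0}$ with $j_0$ large. Put $R_{j_0}=R/2$ and $R_{j+1}=2^{-4j^2}R_j$. Let $A_j$ be the set of $x\in B_R(y)$ with $a(x,R_l)\le2^{-l}$ for $j_0\le l\le j$. Then $A_{j_0}=B_R(y)$, and for $x\in A_j$,
\begin{equation}\label{sched}
\sum_{R_{j+1}\le s\le R/2}a(x,s)^\gamma\le\sum_{l\ge j_0}5l^22^{-\gamma l}\le\sigma_1 .
\end{equation}
Let $A_j'=\{x\in A_j\setminus A_{j+1}:r_u(x)\le R_{j+1}\}$. By Proposition \ref{dini}, $A_j'$ is covered by balls of radius $R_j$, centered in $A'_j$, with content at most $CR^k$. Apply Corollary \ref{step} $j$ times in succession with $a=2^{-j}$. Each application halves the content. We obtain a cover of $A_j'$ by balls with radii in $[R_{j+1},R_j]$ and content at most $C2^{-j}R^k$. For large $j_0$ the total content over all $j$ is at most $\frac12R^k$. Each of these balls satisfies the hypothesis of the proposition again.

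Fix a packing, and let $K<\infty$ be the supremum of its mass over all balls satisfying the hypothesis. Consider a member with $R_{j+1}<r_i\le R_j$. If $x_i\in A_j$, it satisfies \eqref{sched}. Otherwise $x_i\in A_l'$ for some $l<j$, and $x_i$ lies in a covering ball of radius at least $r_i$. By Proposition \ref{dini}, $K\le C+\frac12K$.

The singular points in $\bigcap A_j$ are handled by the second part of Proposition \ref{dini}. The others are covered by balls of content at most $\frac12R^k$, in which we repeat the argument. The set of points that are never handled is $\Hm^k$-null.
\end{proof}

\section{From necks to sharp estimates}

From now on $M$ is as in Theorem \ref{main}. Let $\epsilon_1$ correspond to $a_1$ in Proposition \ref{chart}. Call $x$ \emph{flat at scale $s$} if $s\le\epsilon_1^2$ and $\V(x,s/\epsilon_1)\ge1-\epsilon_1$. Then Proposition \ref{flat} applies to $B_{4s}(x)$.

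\begin{prop}\label{neck}
There are $\delta_1,C_1>0$ such that every $\delta_1$-neck has mass at most $C_1$.
\end{prop}

\begin{proof}
The cylinders whose volume ratio is at most $1-\epsilon_1/2$ form a compact set. By Proposition \ref{edge}, none of them splits off $\R^{k+1}$. So there is $\epsilon>0$ such that their balls about the vertex are not $(k+1,2\epsilon)$-splitting. Let $\beta$ be as in Proposition \ref{strata}. For small $\delta_1$ we conclude:
\begin{equation}\label{nonsplit}
\parbox{11cm}{if $x$ is $\delta_1$-cylindrical and not flat at scale $s$, then no $B_t(x)$ with $\beta s/2\le t\le s$ is $(k+1,\epsilon)$-splitting.}
\end{equation}
Decreasing $\delta_1$, we may also assume that every $\delta_1$-neck is a $\beta_1$-packing.

Consider a neck in $B_R(y)$. Proposition \ref{strata} bounds the content of the members that are flat at no scale in $[s_i,R]$. For each other member, let $t_i$ be its largest flat scale in this interval. If some $t_i=R$, Proposition \ref{flat} finishes the proof. Otherwise select disjoint balls $B_{2t_i}(x_i)$ in order of decreasing radius. Their content is at most $CR^k$, by \eqref{nonsplit} and Proposition \ref{strata}. Each remaining member has its center in a selected $B_{4t_i}(x_i)$ and radius at most $t_i$. Apply Proposition \ref{flat} to these balls.
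\end{proof}

It remains to control the drift of $\theta$. Call $x$ \emph{$\sigma$-tame} on $[r,R]$ if $\theta(x,s)\le\theta(x,s')+\sigma$ for all scales $r\le s\le s'\le R$. Then $\theta(x,\cdot)$ is within $\sigma$ of a bounded monotone function. So if $\sigma\le\lambda/10$, the point $x$ has at most $C(\lambda)$ $\lambda$-unsteady scales in $[r,R]$. Let $\lambda_1$ correspond to $\delta_1,C_1$ in Lemma \ref{cover}. For $\sigma\le\lambda_1/10$, that lemma gives:
\begin{equation}\label{tame}
\parbox{11cm}{a $\lambda_1$-packing whose centers are $\sigma$-tame on $[r_i,R]$ has mass at most $C$ in every ball of radius $R$.}
\end{equation}

\begin{lem}\label{drift}
Given $0<\sigma\le\lambda_1/10$ and $\epsilon>0$, there are $\beta\in(0,\lambda_1]$ and $D_0>0$ with the following property. Let $R\le D_0$ and $A\subset B_R(y)$. Suppose that for each $x\in A$ there is a scale $r(x)\le R$ such that $x$ is not $\sigma$-tame on $[r(x),R]$, and
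\[
r_u(x)\le\beta r(x),\qquad\V(x,r(x))-\V(x,8R)\le D_0 .
\]
Then $A$ is covered by balls of content at most $\epsilon R^k$, in such a way that each $x$ lies in a ball whose radius is a scale in $[r(x),R]$.
\end{lem}

\begin{proof}
By Lemma \ref{sard} there is $\sigma'>0$ such that every interval of length $\sigma$ in the range of $\theta$ contains in its interior a closed interval $I$ of length $\sigma'$ with $\dist(I,\mathcal E)\ge\sigma'$. There is also $\delta>0$ such that $x$ is not $\delta$-cylindrical at scale $s$ when $\theta(x,s)$ lies in such an interval. Take $\beta\le\lambda_1$ as in Lemma \ref{count} for this $\delta$.

Fix $x\in A$, and follow $\theta(x,s)$ as $s$ decreases from $R$. In each step it increases by at most $CD(x,s)^\gamma\le CD_0^\gamma\le\sigma'/4$. By the time tameness first fails, it has crossed one of the intervals $I$ upwards. So there are scales $r(x)\le s_0<s_1\le R$ such that $x$ is tame on $[s_0,R]$, $\theta(x,s)\in I$ for $s\in[s_0,s_1]$, and
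\[
\frac{\sigma'}2\le\theta(x,s_0)-\theta(x,s_1)\le C\sum_{s_0<2^Js_0\le s_1}D(x,2^Js_0)^\gamma .
\]
If every term were at most $J^{-2}$, the right side would be at most $CD_0^{\gamma/2}$, which is impossible for small $D_0$. So for some $s=2^Js_0\le s_1$,
\[
D(x,s)>J^{-2/\gamma},\qquad\text{and necessarily }J\ge J_0:=cD_0^{-\gamma/2}.
\]
Let $A_{J,s}$ be the set of $x\in A$ that produce this pair $(J,s)$.

Fix $J$. For each $s$, let $t$ be the largest scale below $cJ^{-2/\gamma}s$. For large $J_0$ we have $t\ge2^{-J/2}s$. Cover $A_{J,s}$ by the balls of radius $t$ about a maximal $t$-separated subset. By \eqref{D}, $D(\cdot,s)\ge\frac12J^{-2/\gamma}$ on the doubles of these balls. So the doubles, taken over all $s$, have overlap at most $CJ^{2/\gamma}$. The centers are tame down to $t$. By \eqref{colour} and \eqref{tame}, applied to finite subfamilies, the total content is at most $CJ^{2/\gamma}R^k$.

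The points of $A_{J,s}$ are not $\delta$-cylindrical at any scale in $[2^{-J}s,t]$. By Lemma \ref{count}, those in one ball of radius $t$ are covered by balls of radius $2^{-J}s$ with content at most $C2^{-J/4}t^k$. Altogether the content is at most $C\sum_{J\ge J_0}J^{2/\gamma}2^{-J/4}R^k$. This is less than $\epsilon R^k$ when $D_0$ is small.
\end{proof}

\begin{proof}[Proof of \eqref{maineq}]
Take $\sigma=\lambda_1/10$ and $\epsilon=\frac12$ in Lemma \ref{drift}, and fix a $\beta$-packing. For $V\ge0$, let $K(V)<\infty$ be the supremum, over balls $B_R(y)$ with $R\le D_0$, of the mass of the members with $\V(x_i,8R)\ge V$. Then $K(V)=0$ for $V>1$.

Fix such a ball and these members. Let $t_i\le R$ be the largest scale with $\V(x_i,t_i)\ge V+D_0$, or $t_i=0$ if there is none. In a ball of radius $R'$, the members with $t_i\ge R'$ have mass at most $C(1+K(V+D_0))$, as one sees by covering it with balls of radius $R'/8$. So by Lemma \ref{cover} and Proposition \ref{neck}, the members that are tame on $[\max\{r_i,2t_i\},R]$ have mass at most $C(1+K(V+D_0))$. This includes those for which the interval is empty.

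Lemma \ref{drift} applies to the other centers, with $r(x_i)=\max\{r_i,2t_i\}$. It shows that their mass is at most $\frac12K(V)$. Hence
\[
K(V)\le C\big(1+K(V+D_0)\big).
\]
After at most $1+1/D_0$ steps we obtain $K(0)\le C$.

Thus every $\beta$-packing has bounded mass. In particular, a $4r/\beta$-separated subset of $\{r_u\le r\}\cap B_{5/4}(p)$ has at most $Cr^{-k}$ points. This gives \eqref{maineq} and the bound for $\Hm^k(\Sing u\cap B_1(p))$. The weak $L^3$ bound follows because $|\nabla u|\le1/r_u$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and of the rectifiability in Theorem \ref{main}]
The statements are local. We use the following fact, which is proved by iterating the covering: a set is $\Hm^k$-null if its intersection with every small ball $B_R(y)$ is covered by balls of radius at most $R$ and content at most $\frac12R^k$.

Fix $\delta\le\delta_1$ and a scale $\rho$ with $(C_1+1)C_0\rho\le\frac12$. Let $\lambda\le\lambda_1$ be as in Lemma \ref{split}, and put $\sigma=\lambda/10$. Consider the singular points that are not $\sigma$-tame on any interval $(0,R]$. They form a countable union of sets on each of which $\V(x,0^+)-\V(x,8R_0)\le D_0$ for a fixed $R_0$. By Lemma \ref{drift}, these sets are null. So almost every singular point has only finitely many $\lambda$-unsteady scales.

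Next let $A$ be the set of singular points that have no unsteady scale below a fixed $R_0$, but fail to be $\delta$-cylindrical at arbitrarily small scales. Let $R\le R_0$. The selection made in the proof of Lemma \ref{cover} covers $A\cap B_R(y)$ by balls $B_{4s_i}(x_i)$ with $\sum s_i^k\le(C_1+1)R^k$, where $x_i\in A$ is not $\delta$-cylindrical at scale $s_i$. Lemma \ref{split} improves this to a cover of content at most $\frac12R^k$. So $A$ is null.

Letting $\delta\to0$ along a sequence, we find that at almost every singular point $x$ all tangent maps are cylinders. If such an $x$ is flat at no scale, then $x\in\mathcal S^k(M)$ by \eqref{nonsplit}, and this set is $k$-rectifiable. The singular points that are flat at some scale are covered by countably many balls to which Proposition \ref{flat} applies. So they form a $k$-rectifiable set, and almost all of them are regular points of $M$. This completes the proofs.
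\end{proof}

\end{document}
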